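\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm, mathtools}
\usepackage[hmargin=3cm, vmargin=2.3cm]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\ms}{ss}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\cor}{\Bbbk}
\newcommand*{\T}{\mathcal{T}}
\newcommand*{\PP}{\mathcal{P}}
\newcommand*{\one}{\mathbf{1}}
\newcommand*{\rsect}{\mathrm{R}\Gamma}
\newcommand*{\define}[1]{\textbf{#1}}
\newcommand*{\spa}{\medskip\noindent}
\renewcommand*{\leq}{\leqslant}
\renewcommand*{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
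\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Non-squeezing for differentiable symplectic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove Gromov's non-squeezing theorem, in every dimension, for embeddings which are differentiable at each point and have a locally bounded symplectic derivative.
The derivative need not be continuous, and no approximation by smooth symplectic maps is assumed.
More generally, we prove the energy--capacity inequality for bi-Lipschitz symplectic maps whose blow-ups at every point are close to linear maps.
\end{abstract}

{\small\tableofcontents}

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The non-squeezing theorem of M.~Gromov~\cite{Gr} says that a smooth symplectic embedding of the ball $B^{2n}(R)$ into the cylinder $B^2(r) \times \R^{2n-2}$ exists only if $R \leq r$.
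Being symplectic is a pointwise condition on the first derivative, and the conclusion involves no derivative, so one may ask how much regularity is needed.
The theorem extends to $C^1$ embeddings by smoothing and Moser's argument.
It also passes to uniform limits of smooth symplectic embeddings, which are the objects of $C^0$ symplectic topology (see~\cite{EH, HZ}), and S.~M\"uller~\cite{Mu} proved an approximate version for smooth embeddings $\phi$ with $\phi^*\omega - \omega$ uniformly small.

To our knowledge, the question has remained open for Lipschitz embeddings whose derivative is symplectic almost everywhere, even if the derivative is assumed to exist and to be symplectic at every point.
Smoothing does not apply, since such a derivative can take the value $-\id$ arbitrarily close to a point where it is $\id$, and averages of symplectic matrices can be singular.
Nor can a null set be neglected: K.~Sackel, A.~Song, U.~Varolgunes and J.~Zhu~\cite{SSVZ} squeeze a four-dimensional ball after removing a two-dimensional subset.
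We settle the question for everywhere differentiable Lipschitz maps.

Namely, let $U \subseteq \R^{2n}$ be open and simply connected, and let $\phi \colon U \to \R^{2n}$ be injective and differentiable at every point, with $D\phi$ symplectic and locally bounded.
We prove that
\begin{equation}\label{eq:main}
c_{\mathrm{HZ}}(U) \leq e(\phi(U)),
\end{equation}
where $c_{\mathrm{HZ}}$ is the Hofer--Zehnder capacity and $e$ is the displacement energy.
For smooth $\phi$, this is an inequality of H.~Hofer (see~\cite[Ch.~5]{HZ}).
It implies non-squeezing.

Differentiability enters only through the quantity
\begin{equation}\label{eq:beta}
\beta_\phi(z, r) \coloneqq \inf_{A \text{ linear}} \; \sup_{|v| \leq 1} \left| \frac{\phi(z + rv) - \phi(z)}{r} - Av \right|.
\end{equation}
We find $\delta_0(n, L) > 0$ such that~\eqref{eq:main} holds for every $L$-bi-Lipschitz embedding which is symplectic almost everywhere and satisfies
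\begin{equation}\label{eq:gap}
\limsup_{r \to 0} \beta_\phi(z, r) < \delta_0(n, L) \qquad \text{for all } z \in U.
\end{equation}
No uniformity in $z$ is required.
Thus a Lipschitz symplectic squeezing, if there is one, has a blow-up at a definite distance from all linear maps.
We do not decide whether there is one.
We also do not treat unbounded derivatives, and we do not prove that our maps are limits of smooth symplectic maps.

In place of smooth approximations, we construct a sheaf whose microsupport is the graph of $\phi$.
We use the microlocal theory of M.~Kashiwara and P.~Schapira~\cite{KS}, in the setting of D.~Tamarkin~\cite{Ta}, and the quantization of isotopies of~\cite{GKS}.
Section~\ref{sec:background} collects what we need.
Sheaf-theoretic proofs of smooth non-squeezing theorems are given in~\cite{Ch, Gu}, and T.~Asano and Y.~Ike~\cite{AI} attached sheaves to suitable limits of Hamiltonian diffeomorphisms.
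Their construction starts from an approximating sequence, which we do not have.

In Section~\ref{sec:symbols}, we study kernels whose microsupport stays near the diagonal.

In Section~\ref{sec:quantizable}, we define quantizable homeomorphisms, a non-smooth variant of the quantized contact transformations of~\cite[\S~7.2]{KS}.
We show that the conjugate of a small positive contact isotopy by such a homeomorphism still acts on sheaves.

In Section~\ref{sec:contraction}, we contract a sheaf onto the graph of $\phi$, halving its distance to the graph at each step.
A step consists of local contact moves, and each point is affected by a bounded number of them.
Such a move can be performed both where $\phi$ is known to be quantizable and where $\phi$ is nearly affine at the current scale.
The contraction absorbs the errors, so they do not add up over the scales.
Colimits along positive isotopies appear in the wrapping of C.~Kuo~\cite{Ku}, and the iteration over scales is in the spirit of E.~R.~Reifenberg~\cite{Re}.

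Section~\ref{sec:main} contains the main results.
A Baire category argument, of the kind used for the Looman--Menchoff theorem, shows that~\eqref{eq:gap} implies quantizability at every point.
We then obtain~\eqref{eq:main} by adapting the minimax argument of C.~Viterbo~\cite{Vi}.

\section{Background material}
\label{sec:background}

\subsection{Notation and conventions}

We fix a field $\cor$ and an integer $n \geq 1$, and set $V \coloneqq \R^n$ and $E \coloneqq T^*V = \R^{2n}$, with $\lambda \coloneqq p \, dq$ and $\omega \coloneqq d\lambda$.
Open balls of $E$ are written $B(z, r)$, or $B(r)$ if $z = 0$.
The letters $W, W_i$ denote Euclidean spaces.

\paragraph{Contact flows}
The space $J^1W \coloneqq T^*W \times \R$ carries the contact form $\alpha \coloneqq dt - p \, dq$.
A smooth function $h$ on it defines the contact vector field $X$ with $\alpha(X) = h$.
We write $\theta^h$ for its time-one map.
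If $h$ is nonnegative and compactly supported, we call $\theta^h$ a \define{push}.
Conjugating by a contactomorphism which preserves the coorientation sends pushes to pushes.
If $h$ is independent of $t$, its flow covers the Hamiltonian flow of $h$ on $T^*W$, and above a critical point of $h$ it moves $t$ at speed~$h$.

\paragraph{Capacity and energy}
Let $U \subseteq E$ be open.
A function $h \in C^\infty_c(U)$ is \define{slow} if it is nonnegative, equals its maximum on a nonempty open set, and has no nonconstant periodic orbit of period at most~$1$.
The capacity $c_{\mathrm{HZ}}(U)$ is the supremum of $\max h$ over slow functions.
The energy of a compactly supported Hamiltonian $(H_r)_{r \in [0,1]}$ on $E$ is $\int_0^1 (\max H_r - \min H_r) \, dr$.
The displacement energy of a compact set is the infimum of the energies of the Hamiltonians whose time-one map moves it off itself, and $e(U)$ is the supremum of this number over the compact subsets of $U$.
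We will use the elementary bounds (see~\cite{HZ})
\begin{equation}\label{eq:elementary}
c_{\mathrm{HZ}}(B(R)) \geq \pi R^2
\qquad\text{and}\qquad
e(B^2(r) \times \R^{2n-2}) \leq \pi r^2,
\end{equation}
where $B^2(r)$ lies in the $(q_1, p_1)$-plane.

\subsection{Sheaves}

Sheaves are objects of the unbounded derived category of sheaves of $\cor$-vector spaces, and $\MS(F)$ denotes the microsupport.
The results of~\cite{KS} that we quote hold in this setting (see~\cite{RS} and~\cite[Part~1]{Gu}).

For a manifold $X$, let $\T(X)$ be the category of sheaves $F$ on $X \times \R$ such that
\begin{equation}\label{eq:tamarkin}
\rsect_c\big(\{q\} \times {]-\infty, t[} \, ; F\big) = 0 \qquad\text{for all } (q, t) \in X \times \R.
\end{equation}
It is triangulated and stable under direct sums.
We write covectors on $X \times \R$ as $(q, t; \zeta, \tau)$ and set
\[
\ms(F) \coloneqq \{ (q, p, t) \in T^*X \times \R \mid (q, t; -p, 1) \in \MS(F) \}.
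\]
We call $p$ the momentum.
For instance, $\ms(\cor_{\{t \geq f(q)\}})$ is the $1$-jet of the smooth function $f$.

We recall the following from~\cite[\S~2.2]{Ta} and~\cite{GS}.
If $F \in \T(X)$, then $\tau \geq 0$ on $\MS(F)$, and $F$ vanishes over any open subset of $X$ over which $\ms(F)$ is empty.
Let $T_c$ denote translation by $c$ in the variable $t$.
For $c \geq 0$, convolution with $\cor_{[0, \infty[} \to \cor_{[c, \infty[}$ gives a morphism $F \to T_cF$.
The sheaf $F$ is \define{torsion} if this morphism is zero for some $c$.
Torsion sheaves form a triangulated subcategory.

In a distinguished triangle, the set $\ms$ of each term is contained in the union of those of the other two.
The microsupport of a direct sum is contained in the closure of the union of the microsupports (\cite[Exe.~V.7]{KS}).
Since a sequential homotopy colimit is the cone of an endomorphism of $\bigoplus_{j \geq i} F_j$ for every $i$, we get
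\begin{equation}\label{eq:colim}
\ms\big(\hocolim_j F_j\big) \subseteq \bigcap_i \overline{\bigcup_{j \geq i} \ms(F_j)}.
\end{equation}

\subsection{Kernels}

For $K \in \T(W_1 \times W_2)$ and $F \in \T(W_2 \times W_3)$, the composite $K \circ F \in \T(W_1 \times W_3)$ is the direct image with proper supports of the tensor product of their pullbacks to $W_1 \times W_2 \times W_3 \times \R^2$, under the map which forgets $W_2$ and adds the two real variables.
This operation is associative.
Its unit is $\one \coloneqq \cor_{\{q_1 = q_2, \, t \geq 0\}}$.

We write a point $(q_1, q_2; p_1, -p_2; a)$ of $J^1(W_1 \times W_2)$ as $(y, x, a)$, with $y = (q_1, p_1)$ and $x = (q_2, p_2)$.
The kernel $K$ is \define{proper} if $(y, x, a) \mapsto y$ is proper on $\ms(K)$.

\begin{lemma}\label{lem:compose}
If $K$ is proper, then
\[
\ms(K \circ F) \subseteq \{ (y, w, a + t) \mid (y, x, a) \in \ms(K) \text{ and } (x, w, t) \in \ms(F) \text{ for some } x \}.
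\]
In particular, composites of proper kernels are proper.
\end{lemma}

\begin{proof}
Let $(q_1, q_3, t; \zeta_1, \zeta_3, \tau) \in \MS(K \circ F)$.
The estimates for tensor products (\cite[Cor.~6.4.5]{KS}) and for direct images by linear maps (\cite[Thm.~1.16]{GS}) give sequences
\[
(q_1^i, q_2^i, a^i; \zeta_1^i, \zeta_2^i, \tau^i) \in \MS(K)
\qquad\text{and}\qquad
(\tilde q_2^i, q_3^i, t^i; \tilde\zeta_2^i, \zeta_3^i, \tilde\tau^i) \in \MS(F)
\]
such that $(q_1^i, q_3^i, \zeta_1^i, \zeta_3^i) \to (q_1, q_3, \zeta_1, \zeta_3)$ and
\begin{equation}\label{eq:sequences}
q_2^i - \tilde q_2^i \to 0, \qquad \zeta_2^i + \tilde\zeta_2^i \to 0, \qquad a^i + t^i \to t, \qquad \tau^i, \tilde\tau^i \to \tau.
\end{equation}
If $\tau = 1$ and $K$ is proper, the first sequence has a convergent subsequence.
The second one then converges along the same indices, and the limits are as required.
\end{proof}

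The Fourier kernel $\cor_{\{t \geq q_1 \cdot q_2\}} \in \T(W \times W)$ is invertible, with inverse $\cor_{\{t \geq -q_1 \cdot q_2\}}[\dim W]$ (\cite[Thm.~3.5]{Ta}).
Both are proper, so the Fourier transform acts on $\ms$ by $(q, p, t) \mapsto (-p, q, t - p \cdot q)$.

\begin{lemma}\label{lem:bounded}
Let $W \neq 0$ and $F \in \T(W)$.
Assume that on $\ms(F)$ the momentum is bounded and $t_0 \leq t \leq t_1$.
\begin{enumerate}
\item
Every nonzero covector in $\MS(F)$ has $\tau > 0$.
\item
The sheaf $F$ is zero on $\{t < t_0\}$ and constant on $\{t > t_1\}$.
Its stalk there, denoted by $F_\infty$, vanishes if $\ms(F)$ is compact.
\item
If $F_\infty \simeq \cor$, there is a morphism $F \to \cor_{\{t \geq t_1\}}$ whose cone is supported in $\{t_0 \leq t \leq t_1\}$.
It is an isomorphism over every open set $O \subseteq W$ over which $t = t_1$ on $\ms(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
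(1)
If $|p| \leq C$ on $\ms(F)$, the Fourier transform of $F$ vanishes outside the closed ball of radius $C$.
Write $F$ as the composite of the inverse Fourier kernel with this transform.
On the microsupport of that kernel, $\zeta_1 = \tau q_2$.
Hence~\eqref{eq:sequences} gives $|\zeta| \leq C\tau$ on $\MS(F)$.

\spa
(2)
By~(1), $F$ is constant on both half-spaces, and by~\eqref{eq:tamarkin} it is zero on the lower one.
If $\ms(F)$ is compact, then $F$ vanishes over the complement of a compact subset of $W$, so $F_\infty = 0$.

\spa
(3)
Take the adjunction morphism $F \to \mathrm{R}j_* j^{-1} F$, where $j$ is the inclusion of $\{t > t_1\}$.
Over $O$, its cone is supported in $\{t = t_1\}$ and satisfies~\eqref{eq:tamarkin}, so it is zero.
\end{proof}

\subsection{Positive isotopies}

The next lemma is a standard consequence of~\cite{GKS}.

\begin{lemma}\label{lem:push}
Let $\theta^h$ be a push of $J^1W$ and let $F \in \T(W)$.
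There is a distinguished triangle $F \to F' \to G \xrightarrow{+1}$ in $\T(W)$ with $\ms(F') = \theta^h(\ms(F))$ and $\ms(G) \subseteq \supp h$.
\end{lemma}

\begin{proof}
Let $\ell \colon \R \to [0, 1]$ be smooth and nondecreasing, zero for $s \leq 0$ and equal to $1$ for $s \geq 1$.
The isotopy $\theta^{\ell(s)h}$ defines a homogeneous Hamiltonian isotopy of the complement of the zero section in $T^*(W \times \R)$, which is the identity outside the cone $\Lambda$ over $\supp h$.
By~\cite[Thm.~3.7, Prop.~3.12]{GKS}, there is a sheaf $\tilde F$ on $W \times \R \times \R_s$, equal to the pullback of $F$ for $s < 0$, whose slices satisfy $\ms(\tilde F_s) = \theta^{\ell(s)h}(\ms(F))$.
Moreover, the variable $\sigma$ dual to $s$ equals $-\ell'(s)\tau h$ on $\MS(\tilde F)$.

Let $\pi$ be the projection along $\R_s$.
Since $\sigma \leq 0$, restriction to $\{s < 0\}$ gives $\mathrm{R}\pi_* \tilde F \simeq F$ (\cite[Prop.~5.2.3]{KS}).
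Let $\tilde G$ be the cone of the resulting morphism $\pi^{-1}F \to \tilde F$.
It vanishes for $s < 0$, and also outside the projection of $\supp h$ to $W \times \R$.
Away from $\Lambda$ and the zero section, $\MS(\tilde G)$ lies in $\{\sigma = 0\}$.
By involutivity (\cite[Prop.~6.5.2, Thm.~6.5.4]{KS}), this part of $\MS(\tilde G)$ is invariant under translations in $s$, so it is empty.
Now restrict to $s = 2$, near which the sheaves are constant in $s$.
The sheaf $G \coloneqq \tilde G_2$ has compact support and its nonzero covectors have $\tau > 0$, so it satisfies~\eqref{eq:tamarkin} by the microlocal Morse lemma (\cite[Cor.~5.4.19]{KS}).
Hence so does $F' \coloneqq \tilde F_2$.
\end{proof}

\section{Symbols of kernels}
\label{sec:symbols}

From now on, a kernel is an object of $\T(V \times V)$ unless stated otherwise.
Set $\PP \coloneqq J^1(V \times V)$.
For $(y, x, a) \in \PP$ with $y = (Q, P)$ and $x = (q, p)$, we put
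\begin{equation}\label{eq:coordinates}
b \coloneqq (Q, p), \qquad \xi \coloneqq (P - p, \, q - Q), \qquad u \coloneqq a - p \cdot (Q - q).
\end{equation}
Then $da - P \, dQ + p \, dq = du - \xi \, db$, so $(b, \xi, u)$ identifies $\PP$ with $J^1E$.
The diagonal $\{(x, x, 0)\}$ becomes $\{\xi = 0, \, u = 0\}$.
Distances in $\PP$ are Euclidean distances in these coordinates.
We have
\begin{equation}\label{eq:close}
|y - x| = |\xi|, \qquad |b - x| \leq |\xi|, \qquad |b - y| \leq |\xi|.
\end{equation}
If $(z, y, a)$ and $(y, x, a')$ have coordinates $(b, \xi, u)$ and $(b', \xi', u')$, then the coordinates of $(z, x, a + a')$ satisfy
\begin{equation}\label{eq:product}
\xi'' = \xi + \xi'
\qquad\text{and}\qquad
|u'' - u - u'| \leq |\xi| \, |\xi'|.
\end{equation}

The Fourier transform in $q$, followed by the shear $t \mapsto t - p \cdot Q$, is an equivalence
\[
\Sym \colon \T(V \times V) \to \T(E),
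\]
which we call the \define{symbol}.
It acts on $\ms$ by~\eqref{eq:coordinates}, commutes with convolution in $t$, and sends $\one$ to $\cor_{\{t \geq 0\}}$.
It is defined in the same way in the presence of parameters.

\begin{definition}
A kernel $K$ is \define{$C$-bounded} if $|\xi| + |u| \leq C$ on $\ms(K)$.
It is \define{unital} if it is $C$-bounded for some $C$ and $\Sym(K)_\infty \simeq \cor$.
\end{definition}

Bounded kernels are proper.

\begin{lemma}\label{lem:unital}
A composite of unital kernels is unital.
\end{lemma}

\begin{proof}
Let $K$ and $K'$ be unital and $C$-bounded.
Their composite is bounded by Lemma~\ref{lem:compose} and~\eqref{eq:product}.
Lemma~\ref{lem:bounded}(3) gives morphisms $K \to T_C\one$ and $K' \to T_C\one$.
The symbols of their cones are supported in $\{|t| \leq C\}$, so these cones are torsion.
Therefore the cone $N$ of $K \circ K' \to T_C K' \to T_{2C}\one$ is torsion.
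It is also bounded, so $\Sym(N)$ is constant for large $t$.
For each $c \geq 0$, the morphism $\Sym(N) \to T_c\Sym(N)$ is thus an isomorphism for large $t$.
It follows that $\Sym(N)_\infty = 0$.
\end{proof}

\section{Quantizable maps}
\label{sec:quantizable}

\subsection{Definitions and first properties}

A \define{lifted map} $\hat\phi = (\phi, S)$ consists of a homeomorphism $\phi \colon U \to U'$ between open subsets of $E$ and a continuous function $S \colon U \to \R$, its \define{action}.
For every $W$, it acts on the part of $J^1(V \times W)$ where $x \in U$ by
\[
\hat\phi(x, w, t) \coloneqq (\phi(x), w, t + S(x)), \qquad w \in T^*W.
\]
This defines composites and inverses of lifted maps.
On $\PP$, a lifted map acts on the variables $(y, a)$.
The image of the diagonal is its \define{graph} $\{(\phi(x), x, S(x)) \mid x \in U\}$.

When $\phi$ is locally Lipschitz and symplectic almost everywhere, we always take for $S$ a primitive of $\phi^*\lambda - \lambda$ (Lemma~\ref{lem:lift}).
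If $\phi$ is affine and symplectic, we then speak of a \define{lifted affine map}.
Such a map preserves the contact form.

\begin{definition}\label{def:quantizable}
Let $\hat\phi$ be a lifted map and let $O \subseteq U$ be open.
\begin{enumerate}
\item
A proper kernel $K$ \define{represents} $\hat\phi$ on $O$ if every $(y, x, a) \in \ms(K)$ with $x \in O$ or $y \in \phi(O)$ lies on the graph of $\hat\phi$.
\item
The map $\hat\phi$ is \define{quantizable on $O$} if there are a kernel $K$ representing $\hat\phi$ on $O$, a kernel $K'$ representing $\hat\phi^{-1}$ on $\phi(O)$, and a distinguished triangle
\[
K \circ K' \to \one \to N \xrightarrow{+1}
\]
such that $y \notin \phi(O)$ for all $(y, x, a) \in \ms(N)$.
It is \define{quantizable at $z$} if it is quantizable on some open neighborhood of $z$.
\end{enumerate}
\end{definition}

The points where $\hat\phi$ is quantizable form an open set.
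For $z = (q_0, p_0) \in E$ and $\rho > 0$, we consider the contactomorphism of $J^1V$ and the rescaled lifted map
\[
g_{z, \rho}(q, p, t) \coloneqq (q_0 + \rho q, \; p_0 + \rho p, \; \rho^2 t + \rho \, p_0 \cdot q),
\qquad
\hat\phi^{z, \rho} \coloneqq g_{z, \rho}^{-1} \, \hat\phi \, g_{z, \rho}.
\]

\begin{lemma}\label{lem:invariance}
Quantizability is preserved, at corresponding points, by rescaling and by composition on either side with a lifted affine map.
\end{lemma}

\begin{proof}
The group of lifted affine maps is generated by $(q, p, t) \mapsto (-p, q, t - p \cdot q)$ and by the maps induced by the diffeomorphisms $(q, t) \mapsto (Mq + q_0, t + f(q))$ with $f$ a polynomial of degree at most~$2$.
These are represented on $E$ by the Fourier kernel and by $\cor_{\{Q = Mq + q_0, \, t \geq f(q)\}}$.
Hence every lifted affine map $\hat A$ is represented on $E$ by an invertible kernel $K_A$ whose inverse represents $\hat A^{-1}$.
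We use the pair $(K_A \circ K, \, K' \circ K_A^{-1})$ for $\hat A \hat\phi$, and the pair $(K \circ K_A, \, K_A^{-1} \circ K')$ for $\hat\phi \hat A$.
For conjugation by a dilation, we use the change of variables $(Q, q, t) \mapsto (\rho Q, \rho q, \rho^2 t)$, which respects composition of kernels.
\end{proof}

\subsection{Conjugates of pushes}

\begin{definition}
A homeomorphism $\psi$ of $J^1(V \times W)$ is \define{admissible} if for every $F \in \T(V \times W)$ there is a distinguished triangle $F \to F' \to G \xrightarrow{+1}$ in $\T(V \times W)$ with $\ms(F') \subseteq \psi(\ms(F))$ and $\ms(G)$ compact.
\end{definition}

Pushes are admissible by Lemma~\ref{lem:push}, and composites of admissible maps are admissible by the octahedral axiom.
If $\theta$ is a homeomorphism with compact support in $\{x \in U\}$, we extend $\hat\phi \theta \hat\phi^{-1}$ by the identity.

\begin{proposition}\label{prop:conjugate}
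Let $h \geq 0$ be smooth and compactly supported on $J^1(V \times W)$.
Assume that $\hat\phi$ is quantizable at $x$ for every $(x, w, t) \in \supp h$.
Then $\theta^h$ is a uniform limit of diffeomorphisms $\theta'$, supported in $\supp h$, such that $\hat\phi \theta' \hat\phi^{-1}$ is admissible.
\end{proposition}

\begin{proof}
(i)
Assume first that $\supp h \subseteq \{x \in O\}$, with $O, K, K', N$ as in Definition~\ref{def:quantizable}.
We show that $\psi \coloneqq \hat\phi \theta^h \hat\phi^{-1}$ is admissible.
Given $F$, Lemma~\ref{lem:push} provides a triangle $K' \circ F \to F_1 \to G \xrightarrow{+1}$.
Let $F'$ be the cone of the composite
\[
K \circ G[-1] \longrightarrow K \circ K' \circ F \longrightarrow F.
\]
We obtain distinguished triangles
\[
F \to F' \to K \circ G \xrightarrow{+1}
\qquad\text{and}\qquad
K \circ F_1 \to F' \to N \circ F \xrightarrow{+1},
\]
the second by the octahedral axiom.
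The kernels $K$, $K'$ and $N$ are proper, so Lemma~\ref{lem:compose} applies to all these composites.
The set $\ms(K \circ G)$ is contained in the compact set $\hat\phi(\supp h)$.
Outside this set, $\psi$ is the identity and the first triangle gives $\ms(F') \subseteq \ms(F)$.
Above $\phi(O)$, the set $\ms(N \circ F)$ is empty, so the second triangle gives there
\[
\ms(F') \subseteq \ms(K \circ F_1) \subseteq \hat\phi \theta^h \big( \ms(K' \circ F) \cap \{x \in O\} \big) \subseteq \psi(\ms(F)).
\]
These two regions cover $J^1(V \times W)$.

\spa
(ii)
In general, a partition of unity gives $h = h_1 + \dots + h_l$ with each $h_i \geq 0$ as in~(i).
By the Lie--Trotter formula, $(\theta^{h_1/k} \cdots \theta^{h_l/k})^k$ converges uniformly to $\theta^h$ as $k \to \infty$.
\end{proof}

\section{Contraction onto a graph}
\label{sec:contraction}

The goal of this section is Corollary~\ref{cor:criterion}, a criterion for quantizability.
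Unless indicated otherwise, constants depend only on~$n$.

\subsection{Flatness}

\begin{definition}
A lifted map $(\phi, S)$ is \define{$\epsilon$-small} if its domain contains $B(1/\epsilon)$ and on this ball $|\phi - \id| \leq \epsilon$ and $|S| \leq \epsilon$.
A lifted map $\hat\phi$ is \define{$\epsilon$-flat at $(z, \rho)$} if $(\hat A^{-1} \hat\phi)^{z, \rho}$ is $\epsilon$-small for some lifted affine map $\hat A$.
\end{definition}

Flatness is unchanged by composition on the left with a lifted affine map, and $\hat\phi^{z, \rho}$ is $\epsilon$-flat at $(z', \rho')$ if and only if $\hat\phi$ is $\epsilon$-flat at $(z + \rho z', \rho\rho')$.
If $\hat\phi$ is $\epsilon$-small with $\epsilon \leq 1/2$, then $\phi(B(1/\epsilon))$ contains $B(1/\epsilon - \epsilon)$ by Brouwer's theorem, so $\hat\phi^{-1}$ is $2\epsilon$-small.
Consequently, on a given compact subset of $\PP$, the maps $\hat\phi^{\pm 1}$ are defined and arbitrarily close to the identity once $\epsilon$ is small enough.

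We also write $g_{z, \rho}$ for the contactomorphism $(b, \xi, u) \mapsto (z + \rho b, \rho\xi, \rho^2 u)$ of $\PP$.
A direct computation from~\eqref{eq:coordinates} shows that $\hat\phi^{z, \rho} = g_{z, \rho}^{-1} \hat\phi g_{z, \rho}$ holds on $\PP$ as well.

\subsection{The model contraction}

For $\rho > 0$, we consider the region
\[
Z_\rho \coloneqq \{ (b, \xi, u) \in \PP \mid |\xi| \leq \rho \text{ and } -2\rho^2 \leq u \leq -\rho^2 \}.
\]
It lies below the diagonal, so that it can be brought closer to the diagonal by pushes.

Set $u_0 \coloneqq -3/8$.
If $\kappa$ is a smooth function on $E$, the time-one map of $\kappa(b)(u_0 - u)$ is
\begin{equation}\label{eq:model}
(b, \xi, u) \longmapsto \Big( b, \; e^{-\kappa(b)} \big( \xi - (u - u_0) \, d\kappa(b) \big), \; u_0 + e^{-\kappa(b)}(u - u_0) \Big).
\end{equation}
When such maps are composed, the functions $\kappa$ add up.
Fix a smooth function $\chi \geq 0$, compactly supported in ${]-1, 1[}^{2n}$, with $\sum_{m \in \Z^{2n}} \chi(b - m) = 3$.
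Let $\kappa$ range over the sums $\sum_m s_m \chi(\cdot - m)$ with $s_m \in [0, 1]$.
On the images of $Z_1$ under~\eqref{eq:model}, the pair $(\xi, u)$ then stays in a fixed compact subset of $\{u < u_0\}$.
Choose a smooth function $\chi_1(\xi, u) \geq 0$, compactly supported in $\{u < u_0\}$ and equal to $1$ near that subset.
For $v \in E$, let $\theta_v$ be the push generated by
\[
h_v(b, \xi, u) \coloneqq \chi(b - v) \, \chi_1(\xi, u) \, (u_0 - u).
\]
An \define{$\eta$-copy} of $\theta_v$ is a homeomorphism of $\PP$ which is at uniform distance at most $\eta$ from $\theta_v$ and is the identity outside the $\eta$-neighborhood of $\supp h_v$.

\begin{lemma}\label{lem:model}
There are constants $\eta > 0$ and $C \geq 3$ with the following properties.
\begin{enumerate}
\item
The $\eta$-neighborhood of $\supp h_v$ lies in $\{ |b - v| \leq C, \; |\xi| + |u| \leq C \}$.
\item
Let $R > 0$, and choose an $\eta$-copy $\theta'_m$ of $\theta_m$ for each $m \in \Z^{2n}$ with $|m| \leq R$.
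Then their composite $\Theta'$, in a suitable order, changes $b$ by at most $C$ and satisfies
\[
\Theta'\big(Z_1 \cap \{|b| \leq R - C\}\big) \subseteq Z_{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\eta < 1/2$.
Item~1 holds for $C$ large.
Group the indices $m$ into their $3^{2n}$ classes modulo $3\Z^{2n}$.
Within a class, the $\eta$-neighborhoods of the sets $\supp h_m$ are disjoint.
Let $\Theta_i$ and $\Theta'_i$ be the composites of the $\theta_m$ and of the $\theta'_m$ in the $i$th class.
Then $\Theta'_i$ is $\eta$-close to $\Theta_i$ and changes $b$ by a bounded amount, and $\Theta_i$ is Lipschitz with a constant independent of $R$.
Let $\Theta$ and $\Theta'$ be the composites over all classes, in the same order.
Then $\Theta'$ changes $b$ by a bounded amount and is $C_1\eta$-close to $\Theta$, where $C_1$ is independent of $R$ and $\eta$.

Let $C \geq \sqrt{2n}$.
By the choice of $\chi_1$, on $Z_1 \cap \{|b| \leq R - C\}$ the map $\Theta$ is given by~\eqref{eq:model} with $\kappa = 3$.
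The image satisfies $|\xi| \leq e^{-3}$ and $-0.46 \leq u \leq -0.40$.
Since $Z_{1/2} = \{|\xi| \leq 1/2, \; -1/2 \leq u \leq -1/4\}$, it suffices to take $C_1\eta < 0.04$.
\end{proof}

We fix $\eta$ and $C$ as in this lemma.

\begin{lemma}\label{lem:copies}
There is $\epsilon_1 > 0$ such that the following holds.
Let $\rho > 0$ and $m \in \Z^{2n}$, and let $\hat\phi$ be a lifted map defined on the closed ball $D$ with center $\rho m$ and radius $2C\rho$.
Assume that $\hat\phi$ is quantizable at every point of $D$, or that it is $\epsilon_1$-flat at $(z, \rho)$ for some $z \in D$.
Then $\theta_m$ has an $\eta$-copy $\theta'_m$ such that $\hat\phi \, g_{0, \rho} \, \theta'_m \, g_{0, \rho}^{-1} \, \hat\phi^{-1}$ is admissible.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:model}(1) and~\eqref{eq:close}, the Hamiltonian of the push $g_{0, \rho} \theta_m g_{0, \rho}^{-1}$ is supported in $\{y \in D\}$.
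So the first case follows from Proposition~\ref{prop:conjugate}.

In the second case, set $g \coloneqq g_{z, \rho}$ and $v \coloneqq m - z/\rho$, so that $|v| \leq 2C$.
Choose $\hat A$ such that $\hat f \coloneqq g^{-1} \hat A^{-1} \hat\phi g$ is $\epsilon_1$-small.
The maps $\theta_v$ with $|v| \leq 2C$ are uniformly Lipschitz and supported in a fixed compact set.
Hence, for $\epsilon_1$ small enough, $\theta' \coloneqq \hat f^{-1} \theta_v \hat f$ is an $\eta$-copy of $\theta_v$.
Moreover,
\[
\hat\phi \, g \, \theta' \, g^{-1} \, \hat\phi^{-1} = (\hat A g) \, \theta_v \, (\hat A g)^{-1}
\]
is a push, hence admissible.
We take for $\theta'_m$ the conjugate of $\theta'$ by the translation $g_{0, \rho}^{-1} g$.
\end{proof}

\subsection{Construction of kernels}

We say that a lifted map $\hat\phi$ satisfies condition $(\ast_\epsilon)$ if it is $\epsilon$-small and, for every $z \in B(1/\epsilon)$, it is quantizable at $z$ or it is $\epsilon$-flat at $(z, \rho)$ for all $\rho \in {]0, 1]}$.

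\begin{proposition}\label{prop:kernel}
Set $C' \coloneqq C + 1$.
For every $R > 0$ there is $\epsilon > 0$ with the following property.
If $\hat\phi$ satisfies $(\ast_\epsilon)$, then there is a unital $C'$-bounded kernel $K$ such that every $(y, x, a) \in \ms(K)$ with $\min(|x|, |y|) \leq R$ lies on the graph of $\hat\phi$.
\end{proposition}

\begin{proof}
(i)
Constants.
Set $r \coloneqq R + C' + 1$ and, for $j \geq 0$, set $\rho_j \coloneqq 2^{-j}$ and $r_j \coloneqq r + 4C\rho_j$.
Let
\[
Y \coloneqq \{ |b| \leq r_0 + C, \; |\xi| + |u| \leq C \} \subseteq \PP.
\]
Choose $\epsilon \leq \epsilon_1$ such that $1/\epsilon > r_0 + 2C$, and such that every $\epsilon$-small map and its inverse are defined on $Y$ and move its points by at most $1/2$.

\spa
(ii)
A sequence of kernels.
For $j \geq 0$ and $|m| \leq r_j/\rho_j$, condition $(\ast_\epsilon)$ allows us to apply Lemma~\ref{lem:copies} with $\rho = \rho_j$.
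Compose the resulting copies as in Lemma~\ref{lem:model} and conjugate by $g_{0, \rho_j}$.
This gives a homeomorphism $\Psi_j$ of $\PP$, supported in $Y$ and changing $b$ by at most $C\rho_j$, such that $\hat\phi \Psi_j \hat\phi^{-1}$ is admissible and
\begin{equation}\label{eq:halving}
\Psi_j\big( Z_{\rho_j} \cap \{ |b| \leq r_j - C\rho_j \} \big) \subseteq Z_{\rho_{j+1}}.
\end{equation}
Let $K_0 \coloneqq T_{-3/2}\one$, so that $\ms(K_0) = \{\xi = 0, \, u = -3/2\}$.
Admissibility provides morphisms $K_j \to K_{j+1}$, whose cones have compact $\ms$, with
\[
\ms(K_{j+1}) \subseteq \hat\phi \Psi_j \hat\phi^{-1} (\ms(K_j)).
\]
In particular, $\ms(K_j) \subseteq \ms(K_0) \cup \hat\phi(Y)$, so each $K_j$ is $C'$-bounded.

Set $X_j \coloneqq Y \cap \hat\phi^{-1}(\ms(K_j))$.
Then $X_{j+1} \subseteq \Psi_j(X_j)$.
We claim that
\begin{equation}\label{eq:induction}
X_j \cap \{ |b| \leq r_j \} \subseteq Z_{\rho_j}.
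\end{equation}
For $j = 0$, this holds because $X_0$ is within distance $1/2$ of $\ms(K_0)$.
Assume it for $j$.
A point of $X_{j+1}$ with $|b| \leq r_{j+1} = r_j - 2C\rho_j$ is the image under $\Psi_j$ of a point of $X_j$ with $|b| \leq r_j - C\rho_j$.
So it belongs to $Z_{\rho_{j+1}}$ by~\eqref{eq:halving}.

\spa
(iii)
The limit.
Set $K \coloneqq \hocolim_j K_j$.
It is $C'$-bounded by~\eqref{eq:colim}.
By Lemma~\ref{lem:bounded}(2), the morphisms $\Sym(K_j) \to \Sym(K_{j+1})$ are isomorphisms on $\{t > C'\}$.
Since $\Sym$ commutes with direct sums, $K$ is unital.

Let $\mathsf{p} \in \ms(K)$ satisfy $\min(|x|, |y|) \leq R$, hence $|b| \leq R + C'$.
By~\eqref{eq:colim}, it is the limit of points $\mathsf{p}_j \in \ms(K_j)$ along a sequence of indices tending to infinity.
For large $j$, these points have $|b| \leq r - 1/2$.
They lie in $\hat\phi(Y)$, because the points of $\ms(K_0)$ with $|b| \leq r$ do.
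Thus $\hat\phi^{-1}(\mathsf{p}_j)$ lies in $X_j \cap \{|b| \leq r\}$, hence in $Z_{\rho_j}$ by~\eqref{eq:induction}.
In the limit, $\hat\phi^{-1}(\mathsf{p})$ lies on the diagonal.
\end{proof}

\begin{corollary}\label{cor:criterion}
There is $\epsilon_0 \in {]0, 1]}$ such that, if $\hat\phi$ and $\hat\phi^{-1}$ both satisfy $(\ast_{\epsilon_0})$, then both are quantizable at~$0$.
\end{corollary}

\begin{proof}
Set $M \coloneqq 2C' + C'^2$ and $R \coloneqq 20M$, and let $\epsilon_0 \leq 1$ be given by Proposition~\ref{prop:kernel}.
Let $K$ and $K^-$ be the kernels it provides for $\hat\phi$ and $\hat\phi^{-1}$.
Choose a smooth function $\kappa \geq 0$ on $E$ with $|d\kappa| \leq 1$, zero for $|b| \leq R/4$ and equal to $M$ for $|b| \geq R/2$.
Let $D$ be the unital kernel with symbol $\cor_{\{t \geq -\kappa(b)\}}$, and set $K' \coloneqq K^- \circ D$ and $O \coloneqq B(1)$.
We have $\phi(O) \subseteq B(2)$, and $\ms(D)$ agrees with the diagonal for $|b| \leq R/4$.
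By Lemma~\ref{lem:compose} and~\eqref{eq:close}, $K$ represents $\hat\phi$ on $O$ and $K'$ represents $\hat\phi^{-1}$ on $\phi(O)$.

A point of $\ms(K \circ K')$ has the form $(y, x, a_1 + a_2 + a_3)$ with
\[
(x_1, x, a_1) \in \ms(D), \qquad (x_2, x_1, a_2) \in \ms(K^-), \qquad (y, x_2, a_3) \in \ms(K).
\]
If $|x_1| \leq R - C'$, the last two points lie on the graphs of $\hat\phi^{-1}$ and $\hat\phi$.
Then $y = x_1$ and $a_2 + a_3 = 0$, so our point belongs to $\ms(D)$.
Otherwise, the first point has $\xi = 0$ and $u = -M$.
By~\eqref{eq:close} and~\eqref{eq:product}, our point then satisfies $|b| \geq R/2$ and $u \leq -M + 2C' + C'^2 = 0$.

Hence $u \leq 0$ on $\ms(K \circ K')$, with equality where $|b| < R/4$.
By Lemmas~\ref{lem:unital} and~\ref{lem:bounded}(3), there is a morphism $K \circ K' \to \one$ whose cone $N$ has $|b| \geq R/4$ on $\ms(N)$.
As $|\xi| \leq 2C' + 1$ on $\ms(N)$, we have $|y| > 2$ there.
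So $\hat\phi$ is quantizable on $O$.
The hypotheses are symmetric in $\hat\phi$ and $\hat\phi^{-1}$.
\end{proof}

\section{Main results}
\label{sec:main}

\subsection{Quantization of Lipschitz maps}

An \define{$L$-symplectic map} is a lifted map $(\phi, S)$ such that $\phi$ is $L$-bi-Lipschitz, $S$ is locally Lipschitz, and $dS = \phi^*\lambda - \lambda$ almost everywhere.
The facts about these maps that we need are proved in Appendix~\ref{app:lipschitz}.

\begin{theorem}\label{thm:quantization}
For every $L \geq 1$ there is $\delta_0(n, L) > 0$ such that any $L$-symplectic map on an open set $U \subseteq E$ which satisfies~\eqref{eq:gap} is quantizable at every point of $U$.
\end{theorem}

\begin{proof}
Set $\epsilon \coloneqq \epsilon_0/2$, let $\delta$ be given by Lemma~\ref{lem:flat} for $L$ and $\epsilon$, and set $\delta_0 \coloneqq \delta^2$.
Let $\Sigma$ be the set of $z \in U$ such that $\hat\phi$ is not quantizable at $z$ or $\hat\phi^{-1}$ is not quantizable at $\phi(z)$.
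It is closed in $U$.
Suppose that it is nonempty.

Since $\beta_\phi(z, r)$ is continuous in $z$, the sets
\[
\Sigma_i \coloneqq \{ z \in \Sigma \mid \dist(z, E \setminus U) \geq 1/i \text{ and } \beta_\phi(z, r) \leq \delta^2 \text{ for all } r < 1/i \}
\]
are closed, and they cover $\Sigma$ by~\eqref{eq:gap}.
By Baire's theorem, there are $i$, a point $z_0 \in \Sigma$ and $r_0 > 0$ with $\Sigma \cap B(z_0, r_0) \subseteq \Sigma_i$.
Fix $\rho_0 > 0$ smaller than $\delta/i$ and $\epsilon r_0$.
By Lemma~\ref{lem:flat}(1), there is an $L$-bi-Lipschitz lifted affine map $\hat A$ such that
\[
\hat f \coloneqq (\hat A^{-1} \hat\phi)^{z_0, \rho_0}
\]
is $\epsilon$-small and $f(0) = 0$.
Its inverse $(\hat\phi^{-1} \hat A)^{z_0, \rho_0}$ is $\epsilon_0$-small, and $f(B(1/\epsilon))$ contains $B(1/\epsilon_0)$.

Let $z' \in B(1/\epsilon)$ and $z \coloneqq z_0 + \rho_0 z'$.
If $z \notin \Sigma$, then $\hat f$ is quantizable at $z'$ and $\hat f^{-1}$ is quantizable at $f(z')$, by Lemma~\ref{lem:invariance}.
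If $z \in \Sigma$, then $z \in \Sigma_i$, so Lemma~\ref{lem:flat} applies at $(z, \rho\rho_0)$ for every $\rho \leq 1$.
Its two items show that $\hat f$ is $\epsilon$-flat at $(z', \rho)$ and that $\hat f^{-1}$ is $\epsilon$-flat at $(f(z'), \rho)$.
Thus $\hat f$ and $\hat f^{-1}$ satisfy $(\ast_{\epsilon_0})$.
By Corollary~\ref{cor:criterion} and Lemma~\ref{lem:invariance}, $z_0 \notin \Sigma$, a contradiction.
\end{proof}

\subsection{Spectral values}

We need a sheaf version of the minimax value of~\cite{Vi}.
Such values are well known (see for instance~\cite{AI}), and we prove the three properties that we use.

Let $X \coloneqq E \cup \{\infty\}$ be the $2n$-sphere, and let $G \in \T(X \times \R^2)$.
Assume that every nonzero covector in $\MS(G)$ has $\tau > 0$, and that for some $T > 1$, the sheaf $G$ is zero on $\{t < -T\}$ and is the constant sheaf $\cor$ on $\{t > T - 1\}$.
By~\eqref{eq:tamarkin}, for any locally closed set $A \subseteq X \times \R^2$, restriction to $t = T$ gives
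\begin{equation}\label{eq:top}
\rsect_c\big(A \times {]-\infty, T]} \, ; G\big) \simeq \rsect_c(A; \cor).
\end{equation}
For $v \in \R^2$, a generator of $H^{2n}(X; \cor)$ therefore defines a class $\mu$ on $X \times \{v\} \times {]-\infty, T]}$.
We set
\[
c(v) \coloneqq \sup \{ u \leq T \mid \mu \text{ vanishes in } H^{2n}(X \times \{v\} \times {]-\infty, u]} \, ; G) \}.
\]
This number lies in $[-T, T-1]$ and does not change when $T$ is increased.

\begin{lemma}\label{lem:spectral}
The function $c$ has the following properties.
\begin{enumerate}
\item
Some point of $\ms(G)$ over $v$ has zero momentum along $X$ and $t = c(v)$.
\item
Let $[v_0, v_1]$ be a segment of length $l$ in the positive direction of a coordinate axis.
If the corresponding momentum lies in $[a_-, a_+]$ on the part of $\ms(G)$ over this segment, then $a_- l \leq c(v_1) - c(v_0) \leq a_+ l$.
\item
If $G$ vanishes on $O \times \{v\} \times {]-\infty, u]}$ for some open ball $O \subseteq E$, then $c(v) \geq u$.
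\end{enumerate}
\end{lemma}

\begin{proof}
Restricting the parameter to a point or a line is non-characteristic for $G$, so the estimates of~\cite[\S~5.4]{KS} apply.

\spa
(1)
Otherwise, the direct image to $\R$ of $G|_{X \times \{v\} \times \R}$ is locally constant near $c(v)$.
The restriction maps between the groups in the definition of $c$ are then isomorphisms for $u$ near $c(v)$, which is absurd.

\spa
(2)
Restrict to the line containing the segment, with coordinate $s$ and dual variable $\sigma$, and write the segment as $[s_0, s_1]$.
Let $a > a_+$ and $u < c(v_1)$, and set $Z \coloneqq \{ t \leq u + a(s - s_1) \}$.
Near the segment, the momentum $p_s$ is less than $a$ on $\ms(G)$.
Thus $\MS(G_Z) \subseteq \MS(G) + \MS(\cor_Z)$, and a covector of this set with vanishing $dt$ component has $\sigma = (a - p_s)\tau$ for some $\tau \geq 0$.
So the direct image $G'$ of $G_Z$ to the line has $\sigma \geq 0$ on its microsupport near the segment.
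By the microlocal Morse lemma, $\rsect([s_0, s_1]; G') \to G'_{s_1}$ is an isomorphism.
By~\eqref{eq:top}, with $T$ large, $\mu$ defines a class in the left-hand side.
It vanishes at $s_1$, hence also at $s_0$.
Therefore $c(v_0) \geq u - al$.
This proves the upper bound, and the lower bound follows by reversing $s$.

\spa
(3)
By~\eqref{eq:top}, $\mu$ comes from $H^{2n}_c(O \times \{v\} \times {]-\infty, T]} \, ; G)$.
Its restriction to $\{t \leq u\}$ therefore comes from a group which is zero.
\end{proof}

\subsection{The energy--capacity inequality}

\begin{theorem}\label{thm:energy}
If a lifted map $\hat\phi$ is quantizable at every point of its domain $U$, then $c_{\mathrm{HZ}}(U) \leq e(\phi(U))$.
\end{theorem}

\begin{proof}
Let $h \in C^\infty_c(U)$ be slow, with maximum $m$.
Let $H_r$ be a Hamiltonian whose time-one map displaces $\phi(\supp h)$.
After reparametrizing time, we may assume that $H$ is compactly supported in $E \times {]0, 1[}$.
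We must show that $m$ is at most the energy of $H$.

Let $\hat\gamma_r$ be the lifted maps given by the contact flow of $H$.
For $\nu \in [0, 1]$, let $\hat\psi_\nu \coloneqq \hat\phi \, \theta^{\nu h} \hat\phi^{-1}$, extended by the identity.
These are lifted maps defined on all of $E$.
Fix a smooth function $\nu \colon \R \to [0, 1]$ which is positive exactly on ${]-1, 1[}$ and has $\nu(0) = 1$.

\spa
(i)
A family of sheaves.
Let $F_0 \in \T(V \times V \times \R_s)$ be the pullback of $\one$.
The time-one map of the Hamiltonian $\nu(s)h(y)$ acts by $\theta^{\nu(s)h}$ on $(y, a)$ and adds $\nu'(s)h(y)$ to the momentum of $s$.
The support of this Hamiltonian meets $\hat\phi^{-1}(\ms(F_0))$ in a compact set.
Multiply the Hamiltonian by a nonnegative cutoff function equal to $1$ near the trajectories of that set.
We obtain a push with the same effect on $\hat\phi^{-1}(\ms(F_0))$.
By Proposition~\ref{prop:conjugate}, there are morphisms $F_0 \to F_i$, for $i \geq 1$, whose cones have compact $\ms$, such that $\ms(F_i)$ is within distance $1/i$ of
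\[
\big\{ (y, x, a; s, p_s) \mid (y, x, a) \in \operatorname{graph}(\hat\psi_{\nu(s)}), \; p_s = \nu'(s) \, h(\phi^{-1}(x)) \big\}
\]
and is contained in $\ms(F_0)$ outside a fixed compact set.
Here $h \circ \phi^{-1}$ is extended by zero.

By~\cite[Thm.~3.7]{GKS} (see also~\cite{GS, AI}), there is $K_H \in \T((V \times \R_r) \times V)$, equal to the pullback of $\one$ for $r < 0$, whose set $\ms$ consists of the graphs of the $\hat\gamma_r$, with momentum $p_r = H_r(y)$.
It is proper.
Set
\[
G_i \coloneqq \Sym(K_H \circ F_i) \in \T(E \times \R^2).
\]
By Lemma~\ref{lem:compose}, the sets $\ms(G_i)$ have the following properties.
\begin{itemize}
\item
The momenta and $t$ are bounded independently of $i$, and they vanish when $b$ is outside a fixed ball.
\item
One has $\min H_r \leq p_r \leq \max H_r$.
\item
As $i \to \infty$, any limit point over $(s, r)$ projects to the graph of $\hat\gamma_r \hat\psi_{\nu(s)}$.
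\end{itemize}
For $r < 0$ and $|s|$ large, $G_i$ is $\cor_{\{t \geq 0\}}$, so $(G_i)_\infty \simeq \cor$.
By Lemma~\ref{lem:bounded} and the proof of its third item, $G_i$ is isomorphic to $\cor_{\{t \geq 0\}}$ when $b$ is outside the fixed ball.
So it extends to a sheaf over $X \times \R^2$ to which Lemma~\ref{lem:spectral} applies.

The resulting functions $c_i$ are uniformly bounded and uniformly Lipschitz.
Let $c$ be the locally uniform limit of a subsequence.
By Lemma~\ref{lem:spectral}(1), $c(s, r)$ is the action of $\hat\gamma_r \hat\psi_{\nu(s)}$ at a fixed point of $\gamma_r \psi_{\nu(s)}$.
(Points near $\infty$ give the value $0$, which is such an action.)
By Lemma~\ref{lem:spectral}(2), applied to short segments,
\begin{equation}\label{eq:hofer}
\int_0^1 \min H_r \, dr \leq c(s, 1) - c(s, 0) \leq \int_0^1 \max H_r \, dr.
\end{equation}

\spa
(ii)
The side $r = 0$.
Since $\nu(1) = 0$, we have $c(1, 0) = 0$.
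Let $0 \leq s < 1$.
As $h$ is slow, the fixed points of $\psi_{\nu(s)}$ in $\phi(U)$ are the images of the critical points of $h$.
Thus $c(s, 0)/\nu(s)$ is a critical value of $h$, extended by zero to $E$.
By Sard's theorem and continuity, this quotient is independent of $s$.

Choose a ball $O$ whose closure lies in the image under $\phi$ of the interior of $\{h = m\}$.
If $\nu(s)$ is small, then $\psi_{\nu(s)}$ is uniformly close to the identity.
By~\eqref{eq:close}, every point of the graph of $\hat\psi_{\nu(s)}$ with $b \in \overline{O}$ then has $x$ in that image, so it has $\xi = 0$ and $u = \nu(s)m$.
Given $u_1 < \nu(s)m$, the sheaf $G_i$ therefore vanishes on $O \times \{(s, 0)\} \times {]-\infty, u_1]}$ for large $i$.
Lemma~\ref{lem:spectral}(3) gives $c(s, 0) \geq \nu(s)m$.
Hence $c(0, 0) \geq m$.

\spa
(iii)
The side $r = 1$.
The map $\psi_{\nu(s)}$ preserves $\phi(\supp h)$, which $\gamma_1$ displaces.
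So $\gamma_1 \psi_{\nu(s)}$ and $\gamma_1$ have the same fixed points, with the same actions.
The set of these actions is nowhere dense (\cite[\S~5.2]{HZ}), so $c(0, 1) = c(1, 1)$.
Together with~(ii) and~\eqref{eq:hofer}, this yields
\[
m \leq c(0, 0) \leq c(1, 1) - \int_0^1 \min H_r \, dr \leq \int_0^1 (\max H_r - \min H_r) \, dr. \qedhere
\]
\end{proof}

\subsection{Non-squeezing}

\begin{theorem}\label{thm:main}
Let $U \subseteq \R^{2n}$ be open and simply connected, and let $\phi \colon U \to \R^{2n}$ be injective.
Assume one of the following conditions.
\begin{enumerate}
\item
The map $\phi$ is differentiable at every point, and $D\phi$ is symplectic and locally bounded.
\item
The derivative $D\phi$ is symplectic almost everywhere, and each point of $U$ has an open neighborhood on which, for some $L$, the map $\phi$ is $L$-bi-Lipschitz and satisfies~\eqref{eq:gap}.
\end{enumerate}
Then $c_{\mathrm{HZ}}(U) \leq e(\phi(U))$.
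In particular, if $U$ is a ball of radius $R$ and $\phi(U) \subseteq B^2(r) \times \R^{2n-2}$, then $R \leq r$.
\end{theorem}

\begin{proof}
By invariance of domain, $\phi$ is a homeomorphism onto an open set.
The first condition implies the second by Lemma~\ref{lem:differentiable}.
Under the second, $\phi$ has a lift by Lemma~\ref{lem:lift}.
Quantizability is local, so this lift is quantizable everywhere by Theorem~\ref{thm:quantization}.
We conclude by Theorem~\ref{thm:energy} and~\eqref{eq:elementary}.
\end{proof}

\begin{remark}
The second condition also covers every locally bi-Lipschitz symplectic map whose derivative has vanishing mean oscillation at each point.
Indeed, along a subsequence, the derivatives of the rescalings of $\phi$ at a point then converge in $L^1$ to a constant, so $\beta_\phi(z, r) \to 0$.
For an arbitrary Lipschitz map, Rademacher's theorem gives~\eqref{eq:gap} only almost everywhere.
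This is not enough for our proof, which needs it on the set $\Sigma$.
\end{remark}

\appendix

\section{Appendix: Lipschitz symplectic maps}
\label{app:lipschitz}

We gather here three elementary lemmas.

\begin{lemma}\label{lem:lift}
Let $U \subseteq E$ be open and simply connected, and let $\phi \colon U \to E$ be locally Lipschitz with $D\phi$ symplectic almost everywhere.
Then $\phi^*\lambda - \lambda$ has a locally Lipschitz primitive.
\end{lemma}

\begin{proof}
For locally Lipschitz functions $P$ and $Q$, mollification shows that $d(P \, dQ) = dP \wedge dQ$ as distributions.
Hence the locally bounded form $\phi^*\lambda - \lambda$ is closed, so it is exact.
A distribution with locally bounded differential is a locally Lipschitz function.
\end{proof}

\begin{lemma}\label{lem:differentiable}
Let $\phi \colon U \to E$ be injective and differentiable at every point, with $D\phi$ symplectic and locally bounded.
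Then $\phi$ is locally bi-Lipschitz, and $\beta_\phi(z, r) \to 0$ as $r \to 0$ for every $z \in U$.
\end{lemma}

\begin{proof}
The last claim follows from differentiability.
By invariance of domain, $\phi^{-1}$ is continuous on the open set $\phi(U)$.
It is therefore differentiable, with derivative $(D\phi)^{-1} \circ \phi^{-1}$.
A symplectic matrix has the same operator norm as its inverse.
So both $\phi$ and $\phi^{-1}$ are locally Lipschitz, by the mean value inequality.
\end{proof}

\begin{lemma}\label{lem:flat}
For every $L \geq 1$ and $\epsilon > 0$, there is $\delta > 0$ with the following property.
Let $\hat\phi$ be an $L$-symplectic map whose domain contains the closure of $B(z, \rho/\delta)$, and assume that $\beta_\phi(z, \rho/\delta) \leq \delta^2$.
\begin{enumerate}
\item
The map $(\hat A^{-1} \hat\phi)^{z, \rho}$ is $\epsilon$-small for some $L$-bi-Lipschitz lifted affine map $\hat A$ with $A(z) = \phi(z)$.
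\item
For every $L$-bi-Lipschitz lifted affine map $\hat A'$, the map $\hat\phi^{-1} \hat A'$ is $\epsilon$-flat at $(A'^{-1}\phi(z), \rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that there are counterexamples $\hat\phi_j$ and $\hat A'_j$ with $\delta_j \to 0$.
After translations and a dilation, we may assume that $z = \phi_j(z) = 0$, that $\rho = 1$, and that $A'_j$ is linear.
There are linear maps $A_j$ with $|\phi_j - A_j| \leq \delta_j$ on $B(1/\delta_j)$.
Along a subsequence, $A'_j$ converges to a linear symplectic map $A'$, and $\phi_j$ converges locally uniformly to an $L$-bi-Lipschitz linear map $A$.
Then $D\phi_j \to A$ weakly-$*$ in $L^\infty_{\mathrm{loc}}$, so $\phi_j^*\lambda \to A^*\lambda$ in the same sense.
Thus $A^*\lambda - \lambda$ is closed, which means that $A$ is symplectic.

The maps $f_j \coloneqq A^{-1}\phi_j$ are uniformly Lipschitz and converge locally uniformly to the identity.
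Choose the additive constant in the lift of $A$ so that the action $S_j$ of $\hat f_j$ vanishes at~$0$.
The forms $dS_j = f_j^*\lambda - \lambda$ are uniformly bounded on compact sets and tend weakly to zero.
By the Arzel\`a--Ascoli theorem, $S_j \to 0$ locally uniformly.
So Item~1 holds for large $j$.

The image of $\phi_j$ contains $B(1/(L\delta_j))$, and the uniformly Lipschitz maps $\phi_j^{-1} A'_j$ converge locally uniformly to $A^{-1}A'$.
The same argument gives Item~2 for large $j$.
This is a contradiction.
\end{proof}

\end{document}
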